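\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\def\IP{{\mathbb P}}
\def\IR{{\mathbb R}}
\def\IN{{\mathbb N}}
\def\IZ{{\mathbb Z}}
\def\bP{{\bf P}}
\def\bE{{\bf E}}
\def\cA{{\cal A}}
\def\cC{{\cal C}}
\def\cD{{\cal D}}
\def\cE{{\cal E}}
\def\cF{{\cal F}}
\def\cV{{\cal V}}
\def\ov{\overline}
\def\bl{{\ov{\lambda}}}
\def\ve{\varepsilon}
\def\Cap{{\rm cap}}
\def\n{\noindent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf A UNIVERSAL LOWER BOUND FOR INTERLACEMENT \\ PERCOLATION ON TRANSIENT GRAPHS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{abstract}
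We consider random interlacements on an arbitrary transient weighted graph where each vertex has total weight at most $\bl$, for instance a transient graph with unit weights and degrees at most $\bl$. We show that the vacant set at level $u$ percolates for all $u \le 1/(10\bl)$. No symmetry, growth or isoperimetric assumption is made, and the dependence on $\bl$ is optimal. The result comes from the corresponding statement for the Gaussian free field, whose critical height is shown to be at least $0.46/\sqrt{\bl}$. We also prove that the critical parameter $u_*$ of the vacant set is finite under a weak lower bound on capacities. As a consequence $0 < u_* < \infty$ on every transient quasi-transitive graph.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Sidoravicius and Sznitman proved in \cite{SS} that on $\IZ^d$, $d \ge 3$, the vacant set of random interlacements percolates at small levels. The purpose of this article is to show that the same holds on every transient graph of bounded degree, up to an explicit level which only depends on the bound on the degrees.

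\medskip
Here is the setting, with details postponed to Section 1. We consider an infinite, connected, locally finite graph with vertex set $V$, and symmetric weights $\lambda_{xy} > 0$ on its edges. We write $\lambda_x = \sum_y \lambda_{xy}$. Our standing assumption is that
\begin{equation}\label{0.1}
\mbox{the walk with transition probabilities $\lambda_{xy}/\lambda_x$ is transient, and } \bl := \sup_x \lambda_x < \infty .
\end{equation}
Random interlacements at level $u \ge 0$ form a Poisson cloud of doubly infinite trajectories of this walk, see \cite{Szn10}, \cite{Tei09}. The set $\cV^u$ of vertices which they do not visit is the vacant set. It decreases with $u$, and its law is determined by the identity
\begin{equation}\label{0.2}
\IP[\cV^u \supseteq A] = \exp\{-u \,\Cap(A)\}, \;\mbox{ for finite $A \subseteq V$}.
\end{equation}
We also consider the Gaussian free field $\varphi$ of the graph, with law $\bP$. The critical parameters of the two models are
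\begin{equation}\label{0.3}
\begin{split}
u_* & = \inf\{u \ge 0; \;\mbox{$\IP$-a.s., all connected components of $\cV^u$ are finite}\},
\\
h_* & = \inf\{h \in \IR; \;\mbox{$\bP$-a.s., all connected components of $\{\varphi > h\}$ are finite}\}.
\end{split}
\end{equation}
The normalization of \cite{SS} corresponds to $V = \IZ^d$ with $\lambda_{xy} = \frac{1}{2d}$, so that $\bl = 1$.

\medskip
On $\IZ^d$ the inequalities $0 < u_* < \infty$ are due to \cite{Szn10} and \cite{SS}. A short proof with explicit, but very conservative, bounds appears in \cite{Rath}. It is further known that $u_* \sim \log d$ for large $d$, see \cite{Szn11}, and that the transition is sharp, see \cite{DGRST}. On other graphs the positivity of $u_*$ has been obtained for particular geometries: certain trees and products with $\IZ$ in \cite{Tei09}, \cite{Szn12}, and non-amenable Cayley graphs in \cite{TT}. Drewitz, Pr\'evost and Rodriguez \cite{DPR25} treat graphs with two-sided polynomial bounds on the volume of balls and on the Green function, under an additional condition on the boundaries of sets. This covers transient Cayley graphs of polynomial growth. Recently Chiarini, Liu and Nitzschner \cite{CLN} proved that $0 < u_* < \infty$ on the infinite cluster of supercritical Bernoulli percolation on $\IZ^d$, $d \ge 3$.

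For the free field, the argument of Bricmont, Lebowitz and Maes \cite{BLM} yields $h_* \ge 0$ on any transient graph, cf.~Proposition A.2 of \cite{AS}. The strict inequality is known on $\IZ^d$ by \cite{DPR18}, on the graphs of \cite{DPR25}, and on various trees, see \cite{Szn16}, \cite{AS}, \cite{DGP}.

\medskip
Our main result, cf.~Theorem \ref{theo3.2}, removes all geometric hypotheses. Define
\begin{equation}\label{0.4}
\beta = \frac{\sqrt{8 + \pi/2} - \sqrt{\pi/2}}{4} = 0.4600\ldots, \qquad h_0 = \frac{\beta}{\sqrt{\bl}}, \qquad u_0 = \frac{h_0^2}{2} .
\end{equation}
We show that under the sole assumption (\ref{0.1}),
\begin{equation}\label{0.5}
u_* \ge u_0 > \frac{1}{10\, \bl} \quad \mbox{ and } \quad h_* \ge h_0 .
\end{equation}
More precisely, for every finite $S \subseteq V$ and $0 \le u \le u_0$,
\begin{equation}\label{0.6}
\IP[\mbox{$S$ meets no infinite component of $\cV^u$}] \le \exp\big\{-(\sqrt{u_0} - \sqrt{u})^2 \,\Cap(S)\big\} .
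\end{equation}
In the setting of \cite{SS} this gives $u_* > \frac{1}{10}$ for all $d \ge 3$. The bound on $u_*$ in (\ref{0.5}) is optimal up to the numerical constant, even for unit weights, and $u_*$ can vanish when $\bl = \infty$, see Remark \ref{rem3.3}.

\medskip
The finiteness of $u_*$ does not follow from (\ref{0.1}). We prove it in Theorem \ref{theo4.1} under an assumption which, for bounded degrees, asks that $\Cap(A) \ge c\,(\log (1 + |A|))^{1+\ve}$ for some $c, \ve > 0$ and all finite $A$. As a result, cf.~Corollary \ref{cor4.2},
\begin{equation}\label{0.7}
0 < h_* \le \sqrt{2u_*} < \infty, \;\mbox{ on every transient quasi-transitive graph}.
\end{equation}
To our knowledge neither $u_* > 0$ nor $u_* < \infty$ was known for general amenable Cayley graphs of superpolynomial growth. Let us point out that \cite{SS} also proves percolation of $\cV^u$ inside coordinate planes. That refinement is tied to the structure of $\IZ^d$, and we do not address it.

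\medskip
We now comment on the proofs. By a stochastic domination due to Lupu \cite{Lupu}, see also Zhai \cite{Zhai}, it suffices for (\ref{0.5}) and (\ref{0.6}) to treat the free field. As in \cite{BLM}, we consider the cluster of $S$ in $\{\varphi > h\}$, and the average of $\varphi$ over its outer boundary with respect to the equilibrium measure. This average governs the derivative in $h$ of the law of the cluster, a fact exploited in \cite{DPR23} and \cite{PS}. On the boundary one has $\varphi \le h$, and this is all that is needed for $h_* \ge 0$. Our main contribution is Proposition \ref{prop2.1}. It shows that at a boundary vertex $x$ the field lies on average at least $\beta/\sqrt{\lambda_x}$ {\it below} $h$. The average of $\varphi$ is thus still negative when $0 \le h < h_0$, and a differential inequality concludes the argument. This offers an explanation for the percolation of discrete level sets at positive heights, as asked for in the final remark of \cite{DPR25}.

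The obstacle to such an estimate is entropic repulsion. Given the cluster, the field may be very large at the neighbors of $x$, which pushes $\varphi_x$ close to $h$. For this reason we do not condition on the cluster. We write the equilibrium measure as a sum over escape paths of the walk, and only require that the cluster reaches $x$ and avoids one given path. Under this weaker conditioning the neighbors of $x$ can be controlled by an exploration martingale. Such martingales were used on the cable system in \cite{LW}, \cite{DW}.

The proof that $u_* < \infty$ is a union bound over a dyadic family of sets, in the spirit of \cite{Szn12} and \cite{Rath}. We separate the two halves of such a set by a level set of a hitting probability instead of a ball. These level sets are small even when balls grow exponentially.

\medskip
The article is arranged as follows. Section 1 contains the notation and the comparison between the two models. Section 2 is devoted to Proposition \ref{prop2.1}. In Section 3 we derive (\ref{0.5}) and (\ref{0.6}), and discuss their optimality. Section 4 deals with the finiteness of $u_*$ and with (\ref{0.7}).

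\medskip
All constants in Sections 1 to 3 are explicit. In Section 4 the letter $c$ stands for a positive constant which depends on the weighted graph and may vary between occurrences, whereas $c_0, c_1, c_2$ keep a fixed value.

\section{Notation and some facts about the two models}

In this section we fix notation, recall some potential theory, and compare the vacant set with the level sets of the free field.

\medskip
The graph has no loops or multiple edges. We set $\lambda_{xy} = 0$ when $x,y$ are not neighbors, and $p_{xy} = \lambda_{xy}/\lambda_x$. For $A \subseteq V$ we let $\ov{A}$ be the union of $A$ and of the neighbors of its vertices, and $\partial A = \ov{A} \setminus A$. We write $A \subset\subset V$ when $A$ is finite and non-empty. For $S, O \subseteq V$ we denote by $\cC_S(O)$ the union of the connected components of $O$ which meet $S$. Note that for $S \subseteq \Lambda \subset\subset V$,
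\begin{equation}\label{1.1}
\mbox{the property $\cC_S(O) \subseteq \Lambda$ is decreasing in $O$ and only depends on $O \cap \ov{\Lambda}$.}
\end{equation}

Let $P_x$ be the law of the walk $(X_n)_{n \ge 0}$ started at $x$, let $H_A = \inf\{n \ge 0; X_n \in A\}$ and $T_U = \inf\{n \ge 0; X_n \notin U\}$. When $U \subset\subset V$ or $U = V$, and $A \subseteq U$ is finite, we define the Green function, the equilibrium measure and the capacity relative to $U$ by
\begin{equation}\label{1.2}
\begin{split}
g_U(x,y) & = \lambda_y^{-1} \textstyle\sum_{n \ge 0} P_x[X_n = y, \, n < T_U],
\\
e_{A,U}(x) & = 1_A(x) \,\lambda_x \,P_x[X_n \notin A, \mbox{ for } 1 \le n < T_U], \qquad \Cap_U(A) = \textstyle\sum_x e_{A,U}(x) .
\end{split}
\end{equation}
We omit $U$ when $U = V$. The following facts are classical, see Chapter 2 of \cite{LP} or Chapter I of \cite{Woess}. The function $g_U$ is symmetric and positive semi-definite, and
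\begin{equation}\label{1.3}
P_x[H_A < T_U] = \textstyle\sum_y g_U(x,y) \,e_{A,U}(y), \;\mbox{ for $x \in V$}.
\end{equation}
With $\cD(f) = \frac{1}{2} \sum_{x,y} \lambda_{xy} (f(x) - f(y))^2$ the Dirichlet form, one has
\begin{equation}\label{1.4}
\Cap_U(A) = \inf\{\cD(f); \;\mbox{$f = 1$ on $A$, and $f$ has finite support contained in $U$}\} .
\end{equation}
In particular $\Cap_U(A)$ increases with $A$. As $U \uparrow V$ it decreases to $\Cap(A)$, and $g_U$ increases to $g$. Moreover
\begin{equation}\label{1.5}
\sup\{\Cap(A); \, A \subset\subset V\} = \infty .
\end{equation}
Indeed by transience there is a unit flow of finite energy from some vertex to infinity. Its energy on the edges not contained in $A$ tends to $0$ as $A \uparrow V$, and it bounds $1/\Cap(A)$ from above by Thomson's principle.

\medskip
The free field $\varphi$ is the centered Gaussian field with covariance $g$. For $U \subset\subset V$ we let $\varphi^U$ be the centered Gaussian field with covariance $g_U$. It vanishes outside $U$, and converges in law to $\varphi$ as $U \uparrow V$. We denote by
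\begin{equation}\label{1.6}
\mbox{$\bP^U_h$ the law of $\psi = \varphi^U - h$,}
\end{equation}
so that $\psi = -h$ outside $U$. Given a finite set $D$, $\kappa \in [0,\infty)^D$ and $b \in \IR^D$, we write $\mu_{D,\kappa,b}$ for the Gaussian law on $\IR^D$ with density proportional to
\begin{equation}\label{1.7}
\exp\Big\{ - \frac{1}{2}\, \cD(f) - \sum_{y \in D} \Big(\frac{\kappa_y}{2} \,f(y)^2 + b_y \,f(y)\Big)\Big\} ,
\end{equation}
where $f \in \IR^D$ is extended by $0$ outside $D$. The Markov property states that for $D \subseteq U$, under $\bP^U_h$, conditionally on the values of $\psi$ outside $D$,
\begin{equation}\label{1.8}
\mbox{$(\psi_y)_{y \in D}$ has law $\mu_{D,0,b}$, with $b_y = - \textstyle\sum_{z \notin D} \lambda_{yz} \psi_z$, and $\psi_y$ has mean $E_y[\psi(X_{T_D})]$.}
\end{equation}

We will use the following result, which is Theorem 3.1 of \cite{Zhai} and a variant of Theorem 3 of \cite{Lupu}. Consider a finite connected weighted graph with a distinguished vertex $v_0$, and the walk started at $v_0$ with exponential holding times of mean $1$. The local time at $x$ is the time spent at $x$ divided by $\lambda_x$. Let $(\ell_x)$ be the local times when the local time at $v_0$ reaches $u > 0$, and let $\eta$ be the free field pinned to $0$ at $v_0$. Then
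\begin{equation}\label{1.9}
\mbox{$(\sqrt{2\ell_x})_x$ is stochastically dominated by $\big((\eta_x + \sqrt{2u})^+\big)_x$.}
\end{equation}
Its consequence below is well known. We give the proof to make clear that no further assumption on the graph is needed.

\begin{lemma}\label{lem1.1}
For $u \ge 0$ and $S \subset\subset V$,
\begin{equation}\label{1.10}
\IP[\cC_S(\cV^u) \mbox{ is finite}] \le \bP[\cC_S(\{\varphi > \sqrt{2u}\}) \mbox{ is finite}] .
\end{equation}
In particular $h_* \le \sqrt{2u_*}$.
\end{lemma}

\begin{proof}
We may assume $u > 0$. Given $U \subset\subset V$, contract $V \setminus U$ to a vertex $v_0$, and set $\cV^u_U = \{x \in U; \,\ell_x = 0\}$. The excursions from $v_0$ which visit $A \subseteq U$ occur at rate $\Cap_U(A)$ per unit of local time at $v_0$. Hence $\cV^u_U$ contains $A$ with probability $\exp\{-u\,\Cap_U(A)\}$. By (\ref{0.2}) and inclusion-exclusion, $\cV^u_U$ converges in law to $\cV^u$ as $U \uparrow V$. By (\ref{1.9}) and the symmetry of the field, $\cV^u_U$ stochastically dominates $\{\varphi^U > \sqrt{2u}\}$. With (\ref{1.1}), letting $U \uparrow V$, we obtain for $S \subseteq \Lambda \subset\subset V$ that
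\[
\IP[\cC_S(\cV^u) \subseteq \Lambda] \le \bP[\cC_S(\{\varphi > \sqrt{2u}\}) \subseteq \Lambda] .
\]
It remains to let $\Lambda \uparrow V$.
\end{proof}

\section{The field at the boundary of a cluster}

In this section we prove the main estimate of the article. We fix $U \subset\subset V$, $S \subseteq U$ and $h \ge 0$, and write $\bP_h$, $\bE_h$ for $\bP^U_h$ and its expectation. We introduce the random subsets of $U$
\begin{equation}\label{2.1}
\cC = \cC_S(\{\psi > 0\}), \qquad K = (S \cup \ov{\cC}) \cap U .
\end{equation}
Thus $K$ is the set of vertices which one inspects in order to determine $\cC$. One has $\psi \le 0$ on $K \setminus \cC$. Moreover, for each possible value $C$ of $\cC$,
\begin{equation}\label{2.2}
\mbox{the event $\{\cC = C\}$ only depends on the values of $\psi$ on $(S \cup \ov{C}) \cap U$.}
\end{equation}
Recall the definition of $\beta$ in (\ref{0.4}).

\begin{proposition}\label{prop2.1}
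Let $x \in B \subseteq U$, and $\cE = \{x \in K, \;\cC \cap B = \emptyset\}$. Then $\psi_x \le 0$ on $\cE$, and
\begin{equation}\label{2.3}
\bE_h[-\psi_x; \,\cE] \ge \frac{\beta}{\sqrt{\lambda_x}} \;\bP_h[\cE] .
\end{equation}
\end{proposition}

The proof uses two lemmas. The first one says that a Gaussian exploration martingale, conditioned to end at a positive value, has a bounded mean, however unlikely the conditioning is.

\begin{lemma}\label{lem2.2}
Let $L$ be a linear form of a non-degenerate centered Gaussian vector, with variance at most $\sigma^2 > 0$. Reveal coordinates of the vector one at a time, the choice of the next coordinate and the decision to stop being measurable functions of the values already revealed. Let $M$ be the conditional expectation of $L$ given what has been revealed when one stops. Then
\begin{equation}\label{2.4}
E[M^+] \le \sigma \sqrt{\pi/2} \;P[M > 0] .
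\end{equation}
\end{lemma}

\begin{proof}
Let $N$ be the number of revealed coordinates, and continue after step $N$ in some fixed order until all $n$ coordinates are known. Let $\xi_k$ be the $k$-th coordinate revealed, centered and normalized conditionally on the previous ones. The $\xi_k$ are independent standard Gaussian variables, and $L = \sum_{k \le n} a_k \xi_k$, where $a_k$ is a function of $\xi_1,\dots,\xi_{k-1}$. For each realization the $a_k$ are the Gram-Schmidt coefficients of $L$ for some ordering of the coordinates, so that $\sum_k a_k^2 \le \sigma^2$. Further $M = \sum_{k \le N} a_k \xi_k$.

Realize the $\xi_k$ as the increments of a Brownian motion over the intervals $[k-1,k]$. Then $M$ is the final value of a stochastic integral with quadratic variation at most $\sigma^2$. By the Dambis-Dubins-Schwarz theorem, cf.~Chapter V of \cite{RY}, we can write $M = W_T$, where $W$ is a Brownian motion started at $0$, relative to some filtration, and $T \le \sigma^2$ is a stopping time.

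For $\ve > 0$ set $\tau_0 = 0$, and for $j \ge 1$,
\[
\rho_j = \inf\{t \ge \tau_{j-1}; \,W_t = \ve\}, \qquad \tau_j = \inf\{t \ge \rho_j; \,W_t = 0\} .
\]
If $W_T > \ve$, then $\rho_j \le T < \tau_j$ for some $j$. Hence $W_T^+ \le \ve + \sum_j 1_{\{\rho_j \le T\}} W_{T \wedge \tau_j}$, and by optional stopping
\begin{equation}\label{2.5}
E[W_T^+] \le \ve + \ve \textstyle\sum_{j} P[\rho_j \le T] .
\end{equation}
Since $T \le \sigma^2$, the events $\{\rho_j \le T, \,\tau_j > \rho_j + \sigma^2\}$, $j \ge 1$, are disjoint and contained in $\{W_T > 0\}$. The strong Markov property and the reflection principle thus give
\begin{equation}\label{2.6}
P[W_T > 0] \ge P[|W_{\sigma^2}| < \ve] \;\textstyle\sum_j P[\rho_j \le T] .
\end{equation}
As $\ve \to 0$ the ratio $\ve / P[|W_{\sigma^2}| < \ve]$ tends to $\sigma \sqrt{\pi/2}$, and (\ref{2.4}) follows from (\ref{2.5}), (\ref{2.6}).
\end{proof}

The second lemma allows us to replace non-positive boundary values by zero boundary values. It is a discrete version of the exploration of negative clusters on the cable system of \cite{Lupu}. Given a finite set $D \subseteq V$, we call a probability on $\IR^D$ {\it basic} if for some $D' \subseteq D$ and $\kappa' \in [0,\infty)^{D'}$, the coordinates in $D \setminus D'$ are deterministic and negative, and the coordinates in $D'$ have law $\mu_{D',\kappa',0}$.

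\begin{lemma}\label{lem2.3}
Let $F$ be a Borel function on $\IR^D$ with at most linear growth, whose integral with respect to each basic probability is non-positive. Then $\int F \,d\mu_{D,\kappa,b} \le 0$, for all $\kappa, b \in [0,\infty)^D$.
\end{lemma}

\begin{proof}
We use induction on $|D|$, and for given $D$ on the number of non-zero coordinates of $b$. If $D = \emptyset$ or $b = 0$, then $\mu_{D,\kappa,b}$ is basic. Otherwise pick $y$ with $b_y > 0$. Let $\pi$ be the law of the hitting time of $b_y$ by a standard Brownian motion, so that $\int e^{-v t^2/2} \,\pi(dv) = e^{-b_y|t|}$. Then for $t \in \IR$,
\begin{equation}\label{2.7}
e^{-b_y t} = \int_0^\infty e^{-v t^2/2} \,\pi(dv) + 2 \sinh(b_y |t|) \,1_{\{t < 0\}} .
\end{equation}
Inserting (\ref{2.7}) in (\ref{1.7}), with $t = f(y)$, we split $\mu_{D,\kappa,b}$ into two non-negative measures.

The first one is a mixture of laws of the form (\ref{1.7}) on $\IR^D$, with $\kappa_y$ replaced by $\kappa_y + v$, and $b_y$ replaced by $0$. By induction it gives a non-positive integral to $F$.

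Under the second one $f(y) < 0$. Conditionally on $f(y) = t$, the other coordinates have a law of the form (\ref{1.7}) on $\IR^{D \setminus \{y\}}$, with $b_z$ replaced by $b_z + \lambda_{yz}|t| \ge 0$. A basic probability on $\IR^{D \setminus \{y\}}$, completed by the value $t$ at $y$, is basic on $\IR^D$. The induction hypothesis therefore applies to the function $F$ with its coordinate $y$ set equal to $t$. So the second measure also gives a non-positive integral to $F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2.1}]
On $\cE$ one has $x \in K \setminus \cC$, whence $\psi_x \le 0$. We may assume that $\bP_h[\cE] > 0$. We write $\sigma = \lambda_x^{-1/2}$ and $m = \sum_y p_{xy} \psi_y$. The main part of the proof consists in showing that
\begin{equation}\label{2.8}
\bE_h[m; \,\cE] \le \sigma \sqrt{\pi/2} \;\bP_h[\cE] .
\end{equation}

\n
{\it Step 1: (\ref{2.8}) implies (\ref{2.3}).} For a standard Gaussian variable $\xi$ and $s \in \IR$, let $r(s) = E[\xi - s \,|\, \xi \ge s]$. We recall the proof of the classical bound, cf.~\cite{Samp},
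\begin{equation}\label{2.9}
r(s) \ge r_0(s) := \frac{\sqrt{s^2 + 8} - s}{4} .
\end{equation}
The number $r(s)$ is the mean of a variable $\zeta$ with density proportional to $e^{-st - t^2/2}$ on $t \ge 0$. In particular $r'(s) = -{\rm var}(\zeta) \le 0$, so that
\[
E[\zeta^2] = 2 \int_0^\infty E[(\zeta - t)^+]\, dt = 2\int_0^\infty P[\zeta > t] \,r(s+t) \,dt \le 2\, r(s)^2 .
\]
Integration by parts gives $E[\zeta^2] + s\,r(s) = 1$. Thus $2r(s)^2 + s\,r(s) \ge 1$, and (\ref{2.9}) follows.

Changing $\psi_x$ within $(-\infty,0]$ does not affect $\cC$. Hence $\cE$ is the intersection of $\{\psi_x \le 0\}$ with an event which only depends on $\psi_y$, $y \ne x$. Given these variables, $\psi_x$ is Gaussian with mean $m$ and variance $\sigma^2$. Since $r_0$ is convex and decreasing, we find with Jensen's inequality and (\ref{2.8}) that
\[
\bE_h[-\psi_x \,|\, \cE] = \sigma \,\bE_h[r(m/\sigma) \,|\, \cE] \ge \sigma \,r_0\big(\bE_h[m/\sigma \,|\, \cE]\big) \ge \sigma \,r_0(\sqrt{\pi/2}) = \sigma \beta .
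\]

\n
{\it Step 2: a sum over paths.} Let $\Gamma$ be the random set of nearest neighbor paths $\gamma = (\gamma_0,\dots,\gamma_n)$, $n \ge 1$, such that
\[
\gamma_0 = x, \qquad \gamma_1,\dots,\gamma_{n-1} \in U \setminus K, \qquad \gamma_n \notin U \setminus K .
\]
For such a path write $p(\gamma) = \prod_{1 \le i \le n} p_{\gamma_{i-1}\gamma_i}$ and $\psi(\gamma) = \psi_{\gamma_n}$. Define
\begin{equation}\label{2.10}
Y = \textstyle\sum_{\gamma \in \Gamma} p(\gamma) \,\psi(\gamma) .
\end{equation}
The weights $p(\gamma)$ add up to $1$, so that $|Y| \le \max |\psi|$. By (\ref{2.2}) and (\ref{1.8}), $Y$ is the conditional expectation of $m$ given $\cC$ and the values of $\psi$ on $K$. Since $\cE$ is determined by $\cC$, the claim (\ref{2.8}) is equivalent to
\begin{equation}\label{2.11}
\bE_h[F] \le 0, \;\mbox{ where } F = \big(Y - \sigma\sqrt{\pi/2}\,\big) \,1_{\cE} .
\end{equation}
We will use the following observation:
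\begin{equation}\label{2.12}
\mbox{if $\gamma \in \Gamma$ and $\psi(\gamma) > 0$, then $n = 1$, $\gamma_1 \in \cC$, and $x \in K$.}
\end{equation}
Indeed $\psi \le 0$ both outside $U$ and on $K \setminus \cC$, so $\gamma_n \in \cC$. Its neighbor $\gamma_{n-1} \in U$ then belongs to $K$, which is only possible when $n = 1$.

\medskip\n
{\it Step 3: removing the constraint on $B$.} Let
\[
\cC' = \cC_B(\{\psi > 0\}), \qquad R = (B \cup \ov{\cC'}) \cap U, \qquad D = U \setminus R .
\]
The events $\{\cC \cap B = \emptyset\}$ and $\{\cC' \cap S = \emptyset\}$ coincide, since both say that no path in $\{\psi > 0\}$ joins $S$ to $B$. Call this event $\cA$, and note that $F = 0$ outside $\cA$.

We condition on $\cC'$ and on the values of $\psi$ on $R$, and assume that $\cA$ occurs. A vertex of $\partial D$ lies either outside $U$ or in $R \setminus \cC'$, so that $\psi \le 0$ on $\partial D$. By (\ref{1.8}) and the analogue of (\ref{2.2}) for $\cC'$, the conditional law of $(\psi_y)_{y \in D}$ is $\mu_{D,0,b}$, for some $b \in [0,\infty)^D$. In view of Lemma \ref{lem2.3}, it suffices for (\ref{2.11}) to prove that
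\begin{equation}\label{2.13}
E'[F] \le 0 ,
\end{equation}
where under $P'$ the field keeps its given values outside $D$, and has on $D$ an arbitrary basic law, with parameters $D'$ and $\kappa'$.

The values on $R$ force the event $\cA$. On this event $\cC$ is disjoint from $\cC'$. In addition $\psi \le 0$ on $R \setminus \cC'$ and on $D \setminus D'$. Recalling that $x \in B \subseteq R$, we see that
\begin{equation}\label{2.14}
x \notin D', \;\mbox{ and $P'$-a.s., $\;\cC \subseteq D'$ and $1_\cE = 1_{\{x \in K\}}$.}
\end{equation}

\n
{\it Step 4: exploration of $\cC$.} Under $P'$ the vector $(\psi_y)_{y \in D'}$ is centered Gaussian. Consider the linear form $L(f) = \sum_{y \in D'} p_{xy} f(y)$. A function $f$ supported in $D'$ vanishes at $x$, and hence
\[
\cD(f) + \textstyle\sum_{y \in D'} \kappa'_y f(y)^2 \ge \sum_y \lambda_{xy} f(y)^2 \ge \lambda_x \,L(f)^2 .
\]
The left-hand side is the quadratic form of the inverse covariance matrix. Therefore $L(\psi)$ has variance at most $\sigma^2$ under $P'$.

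Fix an order on $D'$. At each step reveal $\psi$ at the first unrevealed vertex of $D'$ which belongs to $S$, or neighbors a revealed vertex where $\psi > 0$. Stop when there is no such vertex. Since $\cC \subseteq D'$, the set finally revealed is $K \cap D'$. At a vertex $y \in D' \setminus K$, the conditional mean $\widehat{\psi}$ of the field solves $(\lambda_y + \kappa'_y) \,\widehat{\psi}_y = \sum_{z \in D'} \lambda_{yz} \widehat{\psi}_z$. Iterating this equation, we find that the conditional expectation of $L(\psi)$ equals
\begin{equation}\label{2.15}
M = \sum_{\gamma \in \Gamma} w(\gamma) \,p(\gamma) \,\psi(\gamma), \;\mbox{ where } w(\gamma) = 1_{\{\gamma_1,\dots,\gamma_n \in D'\}} \prod_{0 < i < n} \frac{\lambda_{\gamma_i}}{\lambda_{\gamma_i} + \kappa'_{\gamma_i}} \in [0,1] .
\end{equation}
By (\ref{2.12}) and (\ref{2.14}), $w(\gamma) = 1$ whenever $\psi(\gamma) > 0$. Comparing (\ref{2.10}) and (\ref{2.15}) term by term, we obtain $Y \le M$. Again by (\ref{2.12}) and (\ref{2.14}), $M > 0$ implies that $\cE$ occurs. Lemma \ref{lem2.2} now yields
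\[
E'[Y; \,\cE] \le E'[M^+] \le \sigma \sqrt{\pi/2} \;P'[M > 0] \le \sigma \sqrt{\pi/2} \;P'[\cE] .
\]
This is (\ref{2.13}), and the proof is complete.
\end{proof}

\section{Percolation at explicit levels}

We now turn Proposition \ref{prop2.1} into a differential inequality, and deduce our main results. The numbers $h_0$ and $u_0$ are defined in (\ref{0.4}), and only (\ref{0.1}) is assumed.

\begin{theorem}\label{theo3.1}
For $0 \le h \le h_0$ and $S \subset\subset V$,
\begin{equation}\label{3.1}
\bP[\cC_S(\{\varphi > h\}) \mbox{ is finite}] \le \exp\Big\{ - \frac{1}{2} \,(h_0 - h)^2 \,\Cap(S)\Big\} .
\end{equation}
For $h < h_0$, the set $\{\varphi > h\}$ almost surely has an infinite connected component.
\end{theorem}

\begin{proof}
Choose finite sets $\Lambda$, $U$ with $S \subseteq \Lambda$ and $\ov{\Lambda} \subseteq U$. In the notation of Section 2 define
\begin{equation}\label{3.2}
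q(h) = \bP_h[\cC \subseteq \Lambda] > 0 .
\end{equation}
When $\cC \subseteq \Lambda$ one has $K = S \cup \ov{\cC}$. Consider a possible value $C \subseteq \Lambda$ of $\cC$, and set $A = S \cup \ov{C}$. By (\ref{2.2}), $\bP_h[\cC = C]$ is the probability that $(\psi_x)_{x \in A}$ falls in a fixed subset of $\IR^A$. This Gaussian vector has mean $-h$ in each coordinate, and covariance $(g_U(x,y))_{x,y \in A}$. By (\ref{1.3}) the inverse of this matrix maps the constant vector $1$ to $e_{A,U}$. The logarithmic derivative in $h$ of the density is therefore $-\sum_x e_{A,U}(x)(\psi_x + h)$. Summing over $C$ we obtain
\begin{equation}\label{3.3}
q'(h) = \sum_{x \in U} \bE_h\big[e_{K,U}(x) \,(-\psi_x - h); \;\cC \subseteq \Lambda\big] .
\end{equation}
Let $Z = \{X_1,\dots,X_{T_U}\}$, where the walk is independent of the field. By (\ref{1.2}),
\begin{equation}\label{3.4}
e_{K,U}(x) = \lambda_x \,E_x\big[1_{\{x \in K, \; Z \cap K = \emptyset\}}\big] .
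\end{equation}
Fix $x \in U$ and a realization of the walk started at $x$. If $Z$ meets $S$, the indicator function in (\ref{3.4}) vanishes. Otherwise
\[
\{\cC \subseteq \Lambda, \;x \in K, \;Z \cap K = \emptyset\} = \{x \in K, \;\cC \cap B = \emptyset\}, \;\mbox{ with } B = (\ov{Z} \cap U) \cup (U \setminus \Lambda) .
\]
The set $B$ contains $x$, which is a neighbor of $X_1$. We can thus apply Proposition \ref{prop2.1} for each realization of the walk, and then integrate over the walk. Since $\beta/\sqrt{\lambda_x} \ge h_0$, we find that for $0 \le h \le h_0$,
\begin{equation}\label{3.5}
q'(h) \ge (h_0 - h) \,\bE_h[\Cap_U(K); \;\cC \subseteq \Lambda] \ge (h_0 - h) \,\Cap(S) \,q(h) .
\end{equation}
We integrate $q'/q$ between $h$ and $h_0$, and use $q(h_0) \le 1$. This shows that $q(h)$ is at most the right-hand side of (\ref{3.1}). By (\ref{1.1}), $q(h)$ converges to $\bP[\cC_S(\{\varphi > h\}) \subseteq \Lambda]$ as $U \uparrow V$. Letting then $\Lambda \uparrow V$ we obtain (\ref{3.1}). The last claim follows from (\ref{3.1}), (\ref{1.5}) and monotonicity in $h$.
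\end{proof}

\begin{theorem}\label{theo3.2}
For $0 \le u \le u_0$ and $S \subset\subset V$,
\begin{equation}\label{3.6}
\IP[\cC_S(\cV^u) \mbox{ is finite}] \le \exp\big\{ - (\sqrt{u_0} - \sqrt{u})^2 \,\Cap(S)\big\} .
\end{equation}
For $u < u_0$, the vacant set $\cV^u$ almost surely has an infinite connected component. In particular $u_* \ge u_0 > 1/(10\, \bl)$.
\end{theorem}

\begin{proof}
The bound (\ref{3.6}) follows from Lemma \ref{lem1.1} and (\ref{3.1}) with $h = \sqrt{2u}$. The second claim follows from (\ref{1.5}). Finally $u_0 \bl = \beta^2/2 = 0.1058\ldots$
\end{proof}

\begin{remark}\label{rem3.3} \rm ~

\medskip\n
1) The order $1/\bl$ cannot be improved, even for unit weights. Replace each edge of the $3$-regular tree by $k$ disjoint paths of length two, so that $\bl = 3k$. On the original vertices this network acts as the tree with weights $k/2$. The $n+1$ vertices of a geodesic of the tree thus form a set of capacity $k(n+3)/4$. There are $3 \cdot 2^{n-1}$ such geodesics from a given vertex, and with (\ref{0.2}) we get
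\[
u_* \le \frac{4 \log 2}{k} < \frac{9}{\bl} .
\]
We have not determined the best constant in Theorem \ref{theo3.2}.

\medskip\n
2) The assumption $\bl < \infty$ cannot be dropped. Replace each edge $\{n-1,n\}$ of $\IN$ by $n^2$ disjoint paths of length two, with unit weights. This graph is transient. A trajectory tending to infinity visits all but finitely many of the original vertices, and its complement has no infinite component. Hence $u_* = 0$.

\medskip\n
3) For $d \ge 3$, the infinite cluster of supercritical Bernoulli bond percolation on $\IZ^d$ is almost surely transient, by \cite{GKZ}. With unit weights on this cluster we obtain $u_* > 1/(20d)$ and $h_* > 0.46/\sqrt{2d}$, uniformly over the supercritical phase. The lower bounds in \cite{CLN} are $u_* > 0$ and $h_* \ge 0$.

\medskip\n
4) By symmetry, Theorem \ref{theo3.1} shows that $\{\varphi > h\}$ and $\{\varphi < -h\}$ percolate simultaneously for all $h < h_0$. In particular infinite sign clusters of both signs coexist on every transient graph of bounded degree. \hfill $\square$
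\end{remark}

\section{Absence of percolation for large $u$}

In this section we complete the proof of (\ref{0.7}). Besides (\ref{0.1}) we assume that there are $c_0 > 0$ and $\theta \in (0,1)$ such that
\begin{equation}\label{4.1}
\log |\ov{A}| \le c_0 \,\Cap(A)^\theta, \;\mbox{ for all $A \subset\subset V$}.
\end{equation}
Since $|\ov{A}| \ge 2$, this implies that $c_1 := \inf_x \Cap(\{x\}) > 0$.

\begin{theorem}\label{theo4.1}
Under {\rm (\ref{0.1})} and {\rm (\ref{4.1})} one has $u_* < \infty$.
\end{theorem}

\begin{proof}
For $n \ge 0$ and $A \subset\subset V$, define
\begin{equation}\label{4.2}
\delta_n = (n+2)^{-2}, \qquad N_n(A) = \{y \in V; \;P_y[H_A < \infty] \ge \delta_n\} \supseteq A .
\end{equation}
For any finite $A' \subseteq N_n(A)$, two applications of (\ref{1.3}) give
\[
\delta_n \,\Cap(A') \le \textstyle\sum_{y,z} e_{A'}(y) \,g(y,z) \,e_A(z) \le \Cap(A) \le \bl \,|A| .
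\]
By (\ref{4.1}) the set $N_n(A)$ is therefore finite, and
\begin{equation}\label{4.3}
\log |\partial N_n(A)| \le c_0 \,(\bl \,|A| / \delta_n)^\theta .
\end{equation}
We define families $\cF_n(x)$, $x \in V$, of sets of cardinality $2^n$ by induction. The only element of $\cF_0(x)$ is $\{x\}$. The family $\cF_{n+1}(x)$ consists of the sets $A_1 \cup A_2$ such that
\begin{equation}\label{4.4}
A_1 \in \cF_n(x), \quad A_2 \in \cF_n(y) \mbox{ for some } y \in \partial N_n(A_1), \quad A_2 \cap N_n(A_1) = \emptyset .
\end{equation}
We will show that for some $c_2$ and all $n \ge 0$, $x \in V$,
\begin{align}
& \mbox{every infinite self-avoiding path starting at $x$ contains a set of $\cF_n(x)$,} \label{4.5}
\\
& \Cap(A) \ge c_1 \,2^{n-1}, \;\mbox{ for all $A \in \cF_n(x)$}, \label{4.6}
\\
& \log |\cF_n(x)| \le c_2 \,2^n . \label{4.7}
\end{align}

We prove (\ref{4.5}) by induction, the case $n = 0$ being clear. Assume that the path contains $A_1 \in \cF_n(x)$. It visits the finite set $N_n(A_1)$ for a last time, and its next vertex $y$ belongs to $\partial N_n(A_1)$. From $y$ onwards it is an infinite self-avoiding path which avoids $N_n(A_1)$. This path contains some $A_2 \in \cF_n(y)$, and (\ref{4.4}) holds.

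For (\ref{4.6}), let $A = A_1 \cup A_2$ be as in (\ref{4.4}), and $\nu = e_{A_1} + e_{A_2} - e_A$. Expanding the inequality $\sum_{y,z} \nu(y) g(y,z) \nu(z) \ge 0$ with the help of (\ref{1.3}), we find that
\[
\begin{split}
\Cap(A) & \ge \Cap(A_1) + \Cap(A_2) - 2 \textstyle\sum_y e_{A_2}(y) \,P_y[H_{A_1} < \infty]
\\
& \ge \Cap(A_1) + (1 - 2\delta_n) \,\Cap(A_2) .
\end{split}
\]
The infimum of the capacities of the sets in $\bigcup_x \cF_n(x)$ is thus multiplied by at least $2(1-\delta_n)$ when passing from $n$ to $n+1$. Since $\prod_{n \ge 0} (1 - \delta_n) = \frac{1}{2}$, the claim (\ref{4.6}) follows.

Finally set $a_n = \sup_x \log |\cF_n(x)|$. Then $a_0 = 0$, and by (\ref{4.3}), (\ref{4.4}),
\[
a_{n+1} \le 2 a_n + c_0 \,\big(\bl \,2^n (n+2)^2\big)^\theta .
\]
Dividing by $2^{n+1}$ and summing, we obtain (\ref{4.7}), because $\theta < 1$.

We now combine (\ref{4.5})--(\ref{4.7}) with (\ref{0.2}). For all $x$ and $n$,
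\[
\IP[\mbox{$x$ belongs to an infinite component of $\cV^u$}] \le \sum_{A \in \cF_n(x)} e^{-u \,\Cap(A)} \le e^{2^n (c_2 - u c_1/2)} .
\]
When $u > 2c_2/c_1$ the last expression tends to $0$ with $n$. Hence $u_* \le 2c_2/c_1$.
\end{proof}

Recall that a graph is quasi-transitive when its automorphism group has finitely many orbits on $V$.

\begin{corollary}\label{cor4.2}
On a transient quasi-transitive graph, with unit weights or more generally with weights bounded away from $0$ and $\infty$, one has
\[
0 < h_0 \le h_* \le \sqrt{2u_*} < \infty .
\]
\end{corollary}

\begin{proof}
The degrees are bounded, so (\ref{0.1}) holds. In view of Theorem \ref{theo3.1}, Lemma \ref{lem1.1} and Theorem \ref{theo4.1}, we only need to check (\ref{4.1}). It is a classical consequence of the theorems of Gromov and Trofimov that a transient quasi-transitive graph has at least cubic volume growth. It therefore satisfies the three-dimensional isoperimetric inequality $|\partial A| \ge c\,|A|^{2/3}$, and hence the Sobolev inequality
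\[
\Big(\sum_x f(x)^6\Big)^{1/3} \le c\,\cD(f), \;\mbox{ for all finitely supported $f$},
\]
see Sections 4 and 5 of \cite{Woess}. With (\ref{1.4}) we deduce that $|\ov{A}| \le c\,|A| \le c \,\Cap(A)^3$, and (\ref{4.1}) follows.
\end{proof}

\begin{remark}\label{rem4.3} \rm ~

\medskip\n
1) Some assumption beyond (\ref{0.1}) is needed in Theorem \ref{theo4.1}. In the binary tree, replace each edge between generations $k-1$ and $k$ by a path of length $k^2$, with unit weights. The resulting tree is transient, since $\sum_k k^2 2^{-k} < \infty$. By (\ref{1.4}) and the convergence of $\sum_k k^{-2}$, the initial segments of a given ray have bounded capacity. This ray is thus vacant with positive probability for every $u$, and $u_* = \infty$.

\medskip\n
2) We do not know whether, for graphs of bounded degree, (\ref{4.1}) can be weakened to the uniform transience condition $\inf_x \Cap(\{x\}) > 0$. \hfill $\square$
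\end{remark}

\end{document}
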